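\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Unconditional large gaps between zeroes of $\zeta$]{Unconditionally, a positive proportion of gaps between zeroes of the Riemann zeta-function exceed $3/2$ times the average}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a positive proportion of the gaps between consecutive ordinates of nontrivial zeroes of $\zeta(s)$ exceed $3/2$ times the average spacing. No hypothesis is assumed, and all zeroes are counted, whether or not they lie on the critical line. The best unconditional constant previously known to us was $1+2.36\cdot10^{-6}$. The proof combines a Wirtinger inequality that allows for zeroes off the line, the explicit formula, and a weighted zero-density estimate obtained from the twisted fourth moment.
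\end{abstract}

\maketitle

\section{Introduction}

Denote the nontrivial zeroes of the Riemann zeta-function by $\rho=\beta+i\gamma$, and list their positive ordinates, with multiplicity, as $\gamma_1\le\gamma_2\le\cdots$. There are $N(T)\sim\frac{T}{2\pi}\log T$ of them up to height $T$. As in \cite{CGGGH}, put
\[
D^+(\lambda):=\limsup_{T\to\infty}\frac{\#\{n:\gamma_n\le T,\ \gamma_{n+1}-\gamma_n\le 2\pi\lambda/\log T\}}{N(T)},
\]
and let $\lambda_0$ and $\mu_0$ be the upper and lower limits of $(\gamma_{n+1}-\gamma_n)(\log\gamma_n)/2\pi$. The inequality $D^+(\lambda)<1$ says that a positive proportion of gaps exceed $\lambda$ times the average. It is expected to hold for every $\lambda$.

That it holds for some $\lambda>1$ goes back to Selberg and Fujii; see Heath-Brown's proof in \cite[Section 9.26]{Tit}. Simoni\v{c}, Trudgian and Turnage-Butterbaugh \cite[Theorem 1]{STT} found the first explicit value, roughly $1+10^{-10^{13}}$. Zhao \cite{Zhao} has since obtained every $\lambda<1+2.36\cdot10^{-6}$, and this is the best unconditional result we know of, even for $\lambda_0$. On the Riemann Hypothesis (RH), Wu \cite{Wu} reached $1.6989$ for a positive proportion of gaps, while Durkan and Pearce-Crump \cite{DPC} proved $\lambda_0>3.638$, improving on Bui and Milinovich \cite{BM}.

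A zero off the critical line shares its ordinate with $1-\overline\rho$, so a failure of RH helps to produce small gaps. Indeed the bound $\mu_0\le1/2$, proved on RH by Bondarenko and Heap \cite{BH}, holds unconditionally \cite{DPC}; see also Lamzouri \cite{Lam}. For large gaps such zeroes are a real obstacle. Hall's method \cite{Hall} gives large gaps between \emph{critical} zeroes without any hypothesis, but those gaps might contain ordinates of other zeroes. Even after the work of Alp\"oge and Furman \cite{AF}, almost a third of all zeroes could be available to fill them. Our purpose is to show that they cannot be filled too finely.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for all sufficiently large $T$,
\[
\#\Big\{n: T\le\gamma_n\le2T,\ \gamma_{n+1}-\gamma_n>\frac32\cdot\frac{2\pi}{\log T}\Big\}\ge c\,T\log T.
\]
In particular $D^+(3/2)<1$ and $\lambda_0\ge3/2$.
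\end{theorem}

The proof examines the zeroes near points where $\zeta$ is large. If nearly all gaps were at most $3/2$ times the average, then an inequality of Wirtinger type would force many of the ordinates there to belong to zeroes off the line. Each such ordinate carries two zeroes. The resulting density of zeroes is more than the explicit formula allows, provided that we can control the effect of the real parts $\beta$ on that formula.

To state the two estimates that we need, write $L:=\log T$ and $s:=\frac12+it$. Fix a smooth $\omega\ge0$ supported in $[1,2]$ with $\int\omega^2=1$, and put $\E F:=T^{-1}\int F(t)\omega(t/T)^2\dd t$. Given $\eps>0$, fix a smooth $r_0\ge0$ with compact support in $(0,\eps)$ and $\int r_0=1$. Note that $n_\eps:=\int r_0^2\ge1/\eps$. For a real polynomial $p$ let
\[
Z_p(t):=p\Big(-\frac1L\frac{\mathrm d}{\mathrm ds}\Big)\bigg\{\zeta(s)\sum_n\frac{\mu(n)}{n^s}\int_{(\log n)/L}^\infty r_0(v)\dd v\bigg\}.
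\]
Our weighted mean is
\[
\E_*F:=\frac{\E(|Z_\chi|^2F)}{\E|Z_\chi|^2},\qquad \chi(w):=4w(1-w).
\]
The test function is built from
\begin{equation}\label{eq:g}
g(w):=\frac{\cos(w/2)}{1-w^2/\pi^2}=\prod_{n=3,5,7,\dots}\Big(1-\frac{w^2}{n^2\pi^2}\Big)=\frac\pi2\int_{-1/2}^{1/2}\cos(\pi\xi)e^{i\xi w}\dd\xi.
\end{equation}
With $\kappa:=3\pi/4$ and $z=x+iy$, set
\[
f(z):=\frac3{\pi^2}\,g(\kappa z)^2,\qquad
\psi(z):=\begin{cases}\max\{0,|f(z)|-2\Re f(z)\},&y>0,\\0,&y\le0.\end{cases}
\]
Then $\int_\R f=1$, and $\hat f(\xi):=\int f(x)e^{-2\pi ix\xi}\dd x$ is nonnegative and supported in $[-\frac38,\frac38]$. Finally, rescale the zeroes by $z_\rho=x_\rho+iy_\rho:=iL(\rho-s)/2\pi$, so that $x_\rho=(t-\gamma)L/2\pi$ and $y_\rho=(\beta-\frac12)L/2\pi$, and put
\[
X(t):=\sum_\rho f(z_\rho),\qquad \Sigma(t):=\sum_\rho\psi(z_\rho).
\]
The functional equation shows that $X$ is real.

\begin{theorem}\label{thm:means}
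Fix a sufficiently small $\eps>0$ and a real polynomial $p$. As $T\to\infty$,
\begin{equation}\label{eq:second}
\E|Z_p|^2\to p(0)^2+\int r_0(v)^2\int_0^1p(v+w)^2\dd w\dd v=n_\eps\Big(\int_0^1p^2+O_p(\eps)\Big).
\end{equation}
Moreover $\E|Z_p|^4$ and $\E X^4$ are bounded, and $\limsup\E_*X\le0.717$.
\end{theorem}

The main new ingredient is the following weighted zero-density estimate.

\begin{theorem}\label{thm:density}
Fix a sufficiently small $\eps>0$. For every $M>0$,
\[
\limsup_{T\to\infty}\E_*\min\{M,\Sigma\}\le0.064.
\]
\end{theorem}

Several ideas are taken from earlier work. The use of Wirtinger's inequality is due to Hall \cite{Hall}. Counting zeroes against $|\zeta|^2$ is due to Mueller \cite{Mue}, who assumed RH. A weight with bounded mean square is the usual route to a positive proportion, as in \cite{CGGGH}. The proof of Theorem \ref{thm:density} uses a form of Selberg's weighted Jensen formula \cite{Sel}; Kowalski and Michel \cite{KM} combined that formula with the explicit formula to bound analytic ranks unconditionally.

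In Section \ref{sec:main} we deduce Theorem \ref{thm:main} from Theorems \ref{thm:means} and \ref{thm:density}. In Section \ref{sec:moments} we express mollified moments as determinants and prove Theorem \ref{thm:means}. In Section \ref{sec:density} these determinants lead to a zero detector adapted to the weight, and so to Theorem \ref{thm:density}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

In this section we assume Theorems \ref{thm:means} and \ref{thm:density}. By the former and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\E_*|F|\ll_\eps(\E|F|^2)^{1/2}.
\end{equation}
Put $\tau:=\sum_{n=3,5,\dots}(n\pi)^{-2}=\frac18-\pi^{-2}=0.023678\ldots$, and define
\[
V(x):=\Big(1+\frac45\cdot\frac{\xi^2}{1-\xi^4}\Big)^{-1}\quad\text{for }\xi:=\frac{2|x|}3<1,\qquad V(x):=0\quad\text{for }|x|\ge\frac32.
\]
Observe that $V(x)\ge1-\xi^2\ge1-\xi$.

\begin{remark}
Throughout the paper $T$ tends to infinity before any other parameter is varied, and $\eps$ tends to zero last.
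\end{remark}

\subsection{Lower bounds for the sum over zeroes}

A pair of zeroes $z_\rho,\overline{z_\rho}$ off the line contributes $\max\{2\Re f(z_\rho),|f(z_\rho)|\}$ to $X+\Sigma$. We first show that this is never less than the contribution of one critical zero, and is noticeably more near the origin.

\begin{lemma}\label{lem:pair}
For all $z=x+iy$ we have $\max\{2\Re f(z),|f(z)|\}\ge f(x)+3\pi^{-2}V(x)$.
\end{lemma}

\begin{proof}
The product in \eqref{eq:g} gives $|f(z)|\ge f(x)$. By symmetry and continuity we may therefore assume that $0<x<3/2$ and $y\ge0$. Put $u:=\kappa x$ and $\sigma:=(2x/3)^2$, so that $u^2=(9\pi/8)^2\sigma$. For odd $n\ge3$ let
\[
A_n:=\arctan\frac{\kappa y}{n\pi-u},\qquad B_n:=\arctan\frac{\kappa y}{n\pi+u}.
\]
Then $f(z)/f(x)=e^{\Lambda-i\theta}$, where $\theta=2\sum(A_n-B_n)\ge0$ and
\[
\Lambda=\sum\log(\sec^2A_n\sec^2B_n)\ge\sum(A_n^2+B_n^2)\ge\tfrac12\sum(A_n+B_n)^2.
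\]
Concavity of $\arctan$ gives $B_n\ge\frac{n\pi-u}{n\pi+u}A_n$, that is, $A_n-B_n\le\frac u{n\pi}(A_n+B_n)$. By Cauchy--Schwarz, $\theta^2\le8\tau u^2\Lambda\le2.37\sigma\Lambda$. Since $\log\cos\theta$ is a concave function of $\theta^2$ for $0\le\theta\le\pi/3$, we obtain
\[
\max\{2\cos\theta,1\}e^{\Lambda}\ge\max\{2\cos\theta,1\}e^{\theta^2/(2.37\sigma)}\ge\min\{2,e^{0.46/\sigma}\}.
\]
Also $\log g(u)^2$ is concave in $\sigma$ and $g(9\pi/8)^2=0.5394\ldots>e^{-0.62}$, so $g(u)^2\ge e^{-0.62\sigma}$. It remains to check that
\begin{equation}\label{eq:check}
e^{0.62\sigma}V(x)\le\min\{1,e^{0.46/\sigma}-1\}.
\end{equation}
The left side equals $1$ at $\sigma=0$ and is decreasing, because
\[
-\frac{\mathrm d}{\mathrm d\sigma}\log V=\frac{0.8(1+\sigma^2)}{(1-\sigma^2)(1+0.8\sigma-\sigma^2)}\ge\frac{0.8}{1.16}>0.62.
\]
The right side is nonincreasing and equals $1$ for $\sigma\le0.65$. At $\sigma=0.65$, $0.75$, $0.85$ the left side is below $0.79$, $0.68$, $0.50$. At $\sigma=0.75$, $0.85$, $1$ the right side is above $0.84$, $0.71$, $0.58$. This proves \eqref{eq:check}.
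\end{proof}

\begin{lemma}\label{lem:dense}
Let $(x_j)_{j\in\mathbb Z}$ increase from $-\infty$ to $\infty$. If every interval $[x_j,x_{j+1}]$ meeting $[-4,4]$ has length at most $3/2$, then $\sum_jf(x_j)\ge0.658$.
\end{lemma}

\begin{proof}
The function $f_1:=f\mathbf 1_{[-4,4]}$ is a nonincreasing function of $|x|$. Number the points so that $x_0\le0<x_1$. Whenever $|x_0+3j/2|\le4$ we have $|x_j|\le|x_0+3j/2|$. Hence $\sum f(x_j)\ge\sum f_1(x_0+3j/2)$. Poisson summation gives $\sum f(x_0+3j/2)=2/3$. For $w\ge3$,
\[
g(\pi w)^2\le\frac{\min\{1,\pi(w-3)/2\}^2}{(w^2-1)^2}<0.0067.
\]
So the terms with $|x_0+3j/2|>4$ contribute at most
\[
\frac6{\pi^2}\Big(0.0067+\sum_{j\ge1}\big((3+\tfrac{9j}8)^2-1\big)^{-2}\Big)<\frac6{\pi^2}(0.0067+0.007)<0.0084.\qedhere
\]
\end{proof}

\subsection{Wirtinger's inequality with missing zeroes}

\begin{lemma}\label{lem:wirt}
Let $x_0<\dots<x_m$, and let $Y\in C^2[x_0,x_m]$ be complex-valued with $Y(x_0)=Y(x_m)=0$. Let $\mathcal V$ be a measurable function which equals $1$ on every $[x_j,x_{j+1}]$ longer than $3/2$ and satisfies
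\[
\min\Big\{1,\sum_{j:\,Y(x_j)\ne0}V(x-x_j)\Big\}\le\mathcal V(x)\le1.
\]
Then
\[
\frac49\int|Y|^2-\frac1{\pi^2}\int|Y'|^2\le\frac12\int\mathcal V\,\Big|Y+\frac{Y''}{\pi^2}\Big|^2.
\]
\end{lemma}

\begin{proof}
After cutting the interval at those $x_j$ where $Y$ vanishes, we may assume that $Y(x_j)\ne0$ for $0<j<m$. If $m=1$ and $x_1-x_0\le3/2$, the left side is at most $0$ by Wirtinger's inequality. In all other cases $\mathcal V>0$ on $(x_0,x_m)$. Put $u:=Y+Y''/\pi^2$. Then $\frac12\mathcal V|u|^2\ge\frac23\Re(u\overline Y)-\frac29|Y|^2/\mathcal V$, and integration by parts gives
\[
\frac12\int\mathcal V|u|^2\ge\frac49\int|Y|^2-\frac2{3\pi^2}\int|Y'|^2-\frac29\int\Big(\frac1{\mathcal V}-1\Big)|Y|^2.
\]
As $\frac29\cdot\frac3{20}<\frac1{3\pi^2}$, it suffices to prove on each $[x_j,x_{j+1}]$ that
\begin{equation}\label{eq:hardy}
\int\Big(\frac1{\mathcal V}-1\Big)|Y|^2\le\frac3{20}\int|Y'|^2.
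\end{equation}
If the interval is longer than $3/2$, then $\mathcal V=1$. The same is true if $Y$ vanishes at neither end, since $V\ge1-\xi$. Otherwise let $\xi$ be $2/3$ times the distance from the end where $Y\ne0$. Then $Y$ vanishes at the other end, where $\xi\le1$. With $b(\xi):=4\xi^3/(1-\xi^4)$, integration by parts has no boundary terms and yields
\[
0\le\int\Big|\frac{\mathrm dY}{\mathrm d\xi}+bY\Big|^2\dd\xi=\frac94\int|Y'|^2\dd\xi-\int\frac{12\xi^2}{1-\xi^4}|Y|^2\dd\xi.
\]
Since $1/\mathcal V-1\le\frac45\xi^2/(1-\xi^4)$, this gives \eqref{eq:hardy}.
\end{proof}

\subsection{Proof of the large gaps result}

Call $[\gamma_n,\gamma_{n+1}]$ \emph{long} if its length exceeds $3\pi/L$. Suppose that, along some sequence $T\to\infty$, only $o(TL)$ long gaps have $T\le\gamma_n\le2T$. Let $\mathcal B$ be the set of $t\in[T,2T]$ within $8\pi/L$ of a long gap. Gaps between zeroes are bounded, and
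\[
\sum_{T\le\gamma_n\le2T}(\gamma_{n+1}-\gamma_n)^2\ll T/L;
\]
see Korol\"ev \cite{Kor}. By Cauchy--Schwarz $\mathcal B$ has measure $o(T)$, and so $\E_*\mathbf 1_{\mathcal B}\to0$ by \eqref{eq:CS}. Define $\mathcal V:=1$ on $\mathcal B$, and $\mathcal V:=\min\{1,\sum_{\beta>1/2}V(x_\rho)\}$ elsewhere.

We apply Lemma \ref{lem:wirt} in the variable $x=tL/2\pi$ to $Y:=\omega(t/T)e^{i\pi x}Z_1(t)$. The points $x_j$ correspond to $T$, $2T$ and the distinct ordinates between them. If $Y(x_j)\ne0$, then $x_j$ comes from a zero with $\beta>1/2$, so $\mathcal V$ satisfies the hypotheses. Apart from errors $o(1)$ caused by differentiating $\omega$, we have $Y'=i\pi\omega e^{i\pi x}Z_{1-2w}$ and $Y+Y''/\pi^2=\omega e^{i\pi x}Z_\chi$. Since $\int_0^1(1-2w)^2\dd w=\frac13$ and $\int_0^1\chi^2=\frac8{15}$, the lemma and \eqref{eq:second} give
\begin{equation}\label{eq:lower}
\liminf\E_*\mathcal V\ge2\Big(\frac49-\frac13\Big)\frac{15}8-O(\eps)=\frac5{12}-O(\eps).
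\end{equation}

On the other hand, $X+\Sigma\ge0$ for all $t$ by Lemma \ref{lem:pair}. For $t\notin\mathcal B$, Lemmas \ref{lem:pair} and \ref{lem:dense} give $X+\Sigma\ge0.658+3\pi^{-2}\mathcal V$. This last expression is always less than $1$. Considering the cases $\Sigma\le M$ and $\Sigma>M$ separately, we find that
\[
0.658+\frac3{\pi^2}\mathcal V\le X+\min\{M,\Sigma\}+\mathbf 1_{\mathcal B}+\frac{(1-X)^2}M
\]
for every $M>0$. Take $\E_*$, and use Theorems \ref{thm:means} and \ref{thm:density} with \eqref{eq:CS} and \eqref{eq:lower}. Letting $T\to\infty$, then $M\to\infty$, and then $\eps\to0$, we arrive at
\[
0.7846<0.658+\frac5{4\pi^2}\le0.717+0.064=0.781.
\]
This contradiction proves Theorem \ref{thm:main}. \qed

\subsection{Limitations of the method}

Theorem \ref{thm:main} remains weaker than what is known on RH, and is far from the conjecture $\lambda_0=\infty$. We have not computed the proportion $c$, and we claim nothing new about small gaps. There is a little room in the final inequality, so $3/2$ is not the exact limit of the argument. However, for a general $\lambda$ the factor $\frac49-\frac13$ in \eqref{eq:lower} becomes $\lambda^{-2}-\frac13$. Thus the present choice of $Y$ could not take us beyond $\sqrt3$, even if $\Sigma$ vanished.

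\section{Mollified moments as determinants and the proof of Theorem \ref{thm:means}}\label{sec:moments}

For $q\in C_c^\infty(0,\infty)$, call $\ell(q):=\max\operatorname{supp}q$ the length of $q$. For $a\in\mathbb C$ put
\begin{gather*}
\tilde q(a):=\int q(v)e^{av}\dd v,\qquad K(a):=\int_0^1e^{-aw}\dd w,\\
G(a,q):=\zeta\Big(s+\frac aL\Big)\sum_n\frac{\mu(n)}{n^{s+a/L}}\int_{(\log n)/L}^\infty q(v)e^{av}\dd v.
\end{gather*}
Define $G^*$ in the same way with $\bar s$ in place of $s$, so that $\overline{G(a,q)}=G^*(\bar a,\bar q)$. The main result of this section is the following.

\begin{proposition}\label{prop:det}
Let $m,n\in\{1,2\}$, and let
\[
D:=\det\big(G(a_i,q_j)\big)_{i,j\le m},\qquad D^*:=\det\big(G^*(b_j,q'_i)\big)_{i,j\le n}.
\]
Suppose that $\sum\ell(q_j)<1/4$ and $\sum\ell(q_i')<1/4$. If $m\ne n$, suppose also that the function in the determinant of order one has length less than $1/16$. Then
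\begin{equation}\label{eq:det}
\lim_{T\to\infty}\E(DD^*)=\det\begin{pmatrix}\tilde q_j(a_i)&K(a_i+b_j)\\-\int q_i'q_j&\tilde q_i'(b_j)\end{pmatrix},
\end{equation}
where in each block $i$ indexes rows and $j$ indexes columns. Further, $\E|G(a,q)|^4\ll1$ if $\ell(q)<1/8$. These statements are uniform for shifts in compact sets and for functions in bounded subsets of $C_c^\infty$ with fixed admissible supports.
\end{proposition}

The uniformity lets us differentiate with respect to any parameter on which the data depend holomorphically. The passage from mollifiers to ratios of zeta-functions in the proof is standard; compare \cite{CS}. The shape of \eqref{eq:det} is suggested by the determinantal formulas for ratios of characteristic polynomials in \cite{BOS}.

\subsection{Twisted moments}

For a tuple $\mathbf a$ write $\prod_i\zeta(s+a_i/L)=\sum\sigma_{\mathbf a}(l)l^{-s}$. Let $\mathcal D_{h,k}(\mathbf a,\mathbf b)$ be the meromorphic continuation in the shifts of
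\[
\sum_{hl=kl'}\frac{\sigma_{\mathbf a}(l)\sigma_{\mathbf b}(l')}{hl}.
\]
A \emph{swap} of $(\mathbf a,\mathbf b)$ is a pair $(\mathbf a',\mathbf b')$ obtained by choosing subsets $S\subset\mathbf a$ and $S'\subset\mathbf b$ of equal size, possibly empty, and replacing $S$ by $-S'$ and $S'$ by $-S$. Write $\nu$ for the sum of all the elements of $S$ and $S'$.

\begin{lemma}\label{lem:twist}
Let $n\in\{1,2\}$ and $\vartheta<1/(2n)$. Let $p_h,p'_h\ll_\delta h^\delta$ for every $\delta>0$, and suppose that both sequences vanish for $h>T^\vartheta$. Suppose that the $2n$ numbers $a_i,-b_j$ are bounded, and bounded away from one another. Then, for some $\delta_0>0$,
\begin{multline*}
\E\bigg(\prod_{i\le n}\zeta\Big(s+\frac{a_i}L\Big)\zeta\Big(\bar s+\frac{b_i}L\Big)\sum_{h,k}\frac{p_hp'_k}{h^sk^{\bar s}}\bigg)\\
=\sum_{\rm swaps}\E\Big(\frac t{2\pi}\Big)^{-\nu/L}\sum_{h,k}p_hp'_k\,\mathcal D_{h,k}(\mathbf a',\mathbf b')+O(T^{-\delta_0}).
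\end{multline*}
\end{lemma}

For $n=2$ this is the theorem of Bettin, Bui, Li and Radziwi\l\l\ \cite[Theorem 1.1]{BBLR}. For $n=1$ it is the twisted second moment with shifts, in polarized form; see \cite{You} and \cite{PR}.

\subsection{Proof of Proposition \ref{prop:det}}

Suppose first that $m=n$. By Cauchy's formula we may restrict the shifts to circles about $0$ with distinct radii. If $C$ is large in terms of these radii, then
\[
h^{-a/L}\int_{(\log h)/L}^\infty q(v)e^{av}\dd v=\frac1{2\pi i}\int_{(C)}\frac{\tilde q(c)}{c-a}h^{-c/L}\dd c.
\]
Apply Lemma \ref{lem:twist} and insert this formula, with a variable $c_j$ for $q_j$ and a variable $d_i$ for $q_i'$. For each swap the sum over $h,k$ converges absolutely. Comparison of Euler products shows that it equals
\begin{equation}\label{eq:euler}
\mathcal A\prod_{i,j}\frac{\zeta(1+(a'_i+b'_j)/L)\,\zeta(1+(c_i+d_j)/L)}{\zeta(1+(a'_i+d_j)/L)\,\zeta(1+(c_i+b'_j)/L)},
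\end{equation}
where $\mathcal A$ is an Euler product with factors $1+O(p^{-3/2})$. Each factor is $1$ when all the variables vanish, as $\zeta^n/\zeta^n=1$. Hence \eqref{eq:euler} tends to
\[
R(\mathbf a',\mathbf b'):=\prod_{i,j}\frac{(a'_i+d_j)(c_i+b'_j)}{(a'_i+b'_j)(c_i+d_j)}.
\]
For $1\le\Re z\ll1$ we have $\zeta(1+z/L)\ll L$ and $1/\zeta(1+z/L)\ll|z|/L$. So \eqref{eq:euler} is bounded by a polynomial in the $|c_j|$ and $|d_i|$, uniformly in $T$. The transforms $\tilde q$ decay rapidly, and we may pass to the limit under the integrals. The same reasoning, with $G(a_1,q)G(a_2,q)$ in place of $D$, gives the fourth moment bound.

The limiting integrand is $\prod\tilde q_j(c_j)\prod\tilde q'_i(d_i)$ multiplied by
\begin{equation}\label{eq:cauchy}
\det\Big(\frac1{c_j-a_i}\Big)\det\Big(\frac1{d_i-b_j}\Big)\sum_{\rm swaps}e^{-\nu}R(\mathbf a',\mathbf b')
=\det\begin{pmatrix}\frac1{c_j-a_i}&K(a_i+b_j)\\[2pt]-\frac1{c_j+d_i}&\frac1{d_i-b_j}\end{pmatrix}.
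\end{equation}
To verify this identity, change the signs of both off-diagonal blocks and write $K(a)=(1-e^{-a})/a$. Without the exponentials, the matrix is the Cauchy matrix $(1/(y_j-x_i))$ with $\mathbf x=(\mathbf a,-\mathbf d)$ and $\mathbf y=(\mathbf c,-\mathbf b)$. The coefficient of $e^{-\nu}$ is $(-1)^{|S|}$ times the minor of this Cauchy matrix with rows $S$ and columns $S'$, times its cofactor. Evaluating both by
\[
\det\Big(\frac1{y_j-x_i}\Big)=\frac{\prod_{i<j}(x_i-x_j)(y_j-y_i)}{\prod_{i,j}(y_j-x_i)}
\]
gives the corresponding term on the left of \eqref{eq:cauchy}.

Each $c_j$ occurs in one column on the right of \eqref{eq:cauchy}, and each $d_i$ in one row, so we may integrate entry by entry. This turns $1/(c_j-a_i)$ into $\tilde q_j(a_i)$, and $1/(d_i-b_j)$ into $\tilde q_i'(b_j)$, and $1/(c_j+d_i)$ into $\int q_i'q_j$. We obtain \eqref{eq:det}.

For $m\ne n$ we approximate $G:=G(a,q)$, where $\ell(q)<1/16$, by determinants of order two. Write $\|F\|_k:=\limsup_T(\E|F|^k)^{1/k}$. Take a smooth $r_1$ with compact support in $(1/16,1/8)$ and $\int r_1=1$. For large $b>0$ put $q_b(v):=e^{-bv}r_1(v)$ and
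\[
D_b:=G(a,q)G(b,q_b)-G(a,q_b)G(b,q).
\]
Replacing $\zeta$ by its partial sum of length $T$, with an error $O(T^{-1/2})$, and integrating termwise gives $\E G(b,q_b)\to\tilde q_b(b)=1$. The case $m=n=1$ now shows that
\[
\|G(b,q_b)-1\|_2+\|G(a,q_b)\|_2\ll e^{-b/16},\qquad\|G(b,q)\|_2\ll e^{b\ell(q)}.
\]
Therefore $\|D_b-G\|_1\to0$ as $b\to\infty$.

Consider \eqref{eq:det} with $D=D_b$. The row of $b$ meets the column of $q_b$ in the entry $1$. The other entries of that row are $O(e^{b\ell(q)})$, and the other entries of that column are $O(e^{-b/16})$. So, as $b\to\infty$, the determinant tends to the one with this row and column deleted. Doing this in both factors, and noting that $\int|q_b|^2\ll e^{-b/8}$, gives $\|D_b\|_2\to\|G\|_2$. By H\"older's inequality,
\[
\|D_b-G\|_2^2\le\|D_b\|_2^2-\|G\|_2^2+2\|G\|_4\|D_b-G\|_1^{1/2}\|D_b-G\|_2^{1/2}\to0.
\]
The cases $m\ne n$ thus follow from the case $m=n=2$ on letting $b\to\infty$. \qed

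\subsection{Proof of Theorem \ref{thm:means}}

We have $Z_p=p(-\partial_a)G(a,e^{-av}r_0)|_{a=0}$. Proposition \ref{prop:det} therefore gives \eqref{eq:second} and the bound for $\E|Z_p|^4$.

The explicit formula \cite[Theorem 12.13]{MV} and Stirling's formula give, uniformly for $T\le t\le 2T$,
\[
X=1-2\Re P+O(1/L),\qquad P:=\frac1L\sum_n\frac{\Lambda(n)}{n^s}\hat f\Big(\frac{\log n}L\Big).
\]
The Dirichlet polynomial $P^2$ has length $T^{3/4}$, so $\E X^4\ll1$ by the mean value theorem.

Next we evaluate $\E(P\,G(a,q)G^*(b,q'))$ for $\ell(q),\ell(q')\le\eps$. Lemma \ref{lem:twist} applies because $\frac38+\eps<\frac12$. We argue as above, using also
\[
\hat f(\xi)=\frac1{2\pi i}\int_{(C)}f\Big(\frac u{2\pi i}\Big)e^{-u\xi}\dd u,
\]
where the integrand is $O(|u|^{-4})$. The extra Dirichlet series is
\[
-\frac1L\frac{\zeta'}\zeta\Big(s+\frac uL\Big)=-\frac{\partial}{\partial u'}\frac{\zeta(s+u'/L)}{\zeta(s+u/L)}\bigg|_{u'=u}.
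\]
Differentiating the corresponding Euler product, we see that the polynomial bound for \eqref{eq:euler} persists uniformly in $u$, and that the limit is multiplied by $1/(u+b')-1/(u+d)$. Integration in $u$ turns this factor into $\int_0^\infty\hat f(\xi)(e^{-b'\xi}-e^{-d\xi})\dd\xi$. For fixed $\xi$ the two swaps combine to give
\[
\frac{e^{-b\xi}-e^{-d\xi}}{(c-a)(d-b)}+\frac1{c+d}\bigg(\int_0^{1-\xi}e^{-aw-b(w+\xi)}\dd w-K(a+b)e^{-d\xi}\bigg)
\]
in place of \eqref{eq:cauchy}. Hence $\E(P\,G(a,q)G^*(b,q'))$ tends to
\begin{multline*}
\int_0^{3/8}\hat f(\xi)\bigg\{\Big(\int qq'\Big)\int_0^{1-\xi}e^{-aw-b(w+\xi)}\dd w\\
+\tilde q(a)\int_0^\xi q'(v)e^{b(v-\xi)}\dd v-K(a+b)\int q(v)q'(v+\xi)\dd v\bigg\}\dd\xi.
\end{multline*}
Take $q=e^{-av}r_0$ and $q'=e^{-bv}r_0$ with $|a|,|b|\le1$. Then $\int qq'=n_\eps(1+O(\eps))$, and the last two terms contribute $O(1)$ after integration in $\xi$. Apply $\chi(-\partial_a)\chi(-\partial_b)$ at $a=b=0$. Since
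\[
\frac{15}8\int_0^{1-\xi}\chi(w)\chi(w+\xi)\dd w=1-5\xi^2+5\xi^3-\xi^5\ge1-5\xi^2
\]
and $\hat f\ge0$, we obtain
\[
\limsup\E_*X\le1-f(0)-\frac5{4\pi^2}f''(0)+O(\eps)=1-\frac3{\pi^2}\Big(1-\frac{45}{16}\tau\Big)+O(\eps).
\]
The constant on the right is $0.7162\ldots$, which completes the proof. \qed

\section{The weighted density of zeroes off the line and the proof of Theorem \ref{thm:density}}\label{sec:density}

Define
\[
W(\eta):=9\cdot\frac{1-e^{-16\eta/3}}\eta\cdot\frac{e^{-\eta}-e^{-4\eta/3}}\eta,\qquad U(\eta):=\log(1+W(\eta)).
\]
If $r=16\cdot\mathbf 1_{[3/16,1/4]}$, then $W(\kappa y)=K(4\pi y)\int r(v)^2e^{-4\pi yv}\dd v$. This is the expression which Proposition \ref{prop:det} gives for the \emph{unweighted} variance of a mollified zeta-function. The next result shows that, with a suitable detector, passing to the weighted mean costs essentially nothing.

\begin{proposition}\label{prop:detector}
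Let $\delta>0$, and let $\eps$ be sufficiently small in terms of $\delta$. For almost all $t\in[T,2T]$ there is a function $F(z)$, equal to $\zeta(s-2\pi iz/L)$ times an entire function of $z$, such that
\[
\E_*F(z)=1+o(1),\qquad\E_*|F(z)-1|^2\le(1+\delta)W(\kappa y)+o(1),
\]
uniformly for $z=x+iy$ in compact subsets of $y\ge0$.
\end{proposition}

\begin{proof}
Choose a smooth $r\ge0$ with compact support in $(3/16,1/4)$, with $\int r=1$ and $r^2\le256(1+\delta/2)$. Let $\eps$ be small in terms of $r$. Put $a:=-2\pi iz$, $q:=e^{-av}r$ and $q_0:=e^{-\alpha v}r_0$, so that $\tilde q(a)=\tilde q_0(\alpha)=1$. Define
\[
\Phi_\alpha:=\det\begin{pmatrix}G(\alpha,q_0)&G(\alpha,q)-\tilde q(\alpha)\\G(a,q_0)&G(a,q)-\tilde q(a)\end{pmatrix},\quad
\Phi:=\chi(-\partial_\alpha)\Phi_\alpha\big|_{\alpha=0},\quad F:=1+\frac\Phi{Z_\chi}.
\]
Every term of $G(\alpha,q_0)+\Phi_\alpha$ contains the factor $\zeta(s+a/L)$, so $F$ has the required form.

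Now $\Phi_\alpha$ is a determinant of order two as in Proposition \ref{prop:det}, plus the terms $\tilde q(\alpha)G(a,q_0)-\tilde q(a)G(\alpha,q_0)$. Expanding \eqref{eq:det} along the column of $q$, we see that these terms have the effect of replacing the entries $\tilde q(\alpha)$ and $\tilde q(a)$ by zero. Let $q_0':=e^{-\alpha'v}r_0$. As $r$ and $r_0$ have disjoint supports, $\int qq_0'=0$. So the determinant for $\E(\Phi_\alpha G^*(\alpha',q_0'))$ has a zero column, and it follows that $\E_*F\to1$. In the same way, $\E(\Phi_\alpha\overline{\Phi_{\bar\alpha'}})$ tends to
\[
\det\begin{pmatrix}
1&0&K(\alpha+\alpha')&K(\alpha+\bar a)\\
\tilde q_0(a)&0&K(a+\alpha')&K(a+\bar a)\\
-\int q_0q_0'&0&1&\tilde q_0'(\bar a)\\
0&-\int|q|^2&0&0\end{pmatrix}.
\]
This equals $\int|q|^2$ multiplied by
\begin{multline*}
\Big(\int q_0q_0'\Big)\big\{K(\alpha+\alpha')K(a+\bar a)-K(\alpha+\bar a)K(a+\alpha')\big\}\\
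+\int_0^1\big(e^{-aw}-\tilde q_0(a)e^{-\alpha w}\big)\big(e^{-\bar aw}-\tilde q'_0(\bar a)e^{-\alpha'w}\big)\dd w.
\end{multline*}
Apply $\chi(-\partial_\alpha)\chi(-\partial_{\alpha'})$ at $\alpha=\alpha'=0$, recalling that $\chi(0)=0$ and $a+\bar a=4\pi y$. By \eqref{eq:second}, the first product in braces gives $K(4\pi y)\lim\E|Z_\chi|^2$. The second gives
\[
-\int r_0(v)^2\Big|\int_0^1\chi(v+w)e^{-aw}\dd w\Big|^2\dd v\le0.
\]
The final integral gives
\[
\int_0^1\Big|\int r_0(v)e^{av}\chi(v+w)\dd v\Big|^2\dd w\le e^{4\pi\eps y}.
\]
Since $\lim\E|Z_\chi|^2\ge1/(2\eps)$, we conclude that
\[
\E_*|F-1|^2\le\big(K(4\pi y)+2\eps e^{4\pi\eps y}\big)\int r(v)^2e^{-4\pi yv}\dd v+o(1).
\]
The first part is at most $(1+\delta/2)W(\kappa y)$. The second is $O(\eps e^{-\kappa'y})$ for some $\kappa'>\kappa$ depending only on $r$. It is therefore at most $\frac\delta2W(\kappa y)$ for all $y\ge0$ once $\eps$ is small.
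\end{proof}

\subsection{The size of the correction $\psi$}

The function $\psi$ is continuous and nonnegative, is subharmonic for $y>0$, and vanishes for $y\le0$. Hence it is subharmonic in the whole plane. Also
\begin{equation}\label{eq:psibound}
\psi(z)\ll e^{\kappa y}(1+|z|)^{-4}.
\end{equation}
It follows that $\phi(\eta):=\int_\R\psi(x+i\eta/\kappa)\dd x$ is convex. The function $U$ is convex too, because $1+W$ is the Laplace transform of a positive measure.

\begin{lemma}\label{lem:num}
We have $\int_0^\infty\phi(\eta)U''(\eta)\dd\eta<0.34$.
\end{lemma}

\begin{proof}
Write $g(u+i\eta)=R+iI$ with $R,I$ real, and $\langle H\rangle:=4\pi^{-3}\int_\R H\dd u$. Then $\phi(\eta)=\langle\max\{0,3I^2-R^2\}\rangle$. Parseval's identity applied to \eqref{eq:g} gives
\[
\langle R^2-I^2\rangle=1,\qquad\langle R^2+I^2\rangle=Q:=\frac{\pi^2\sinh\eta}{\eta(\eta^2+\pi^2)}.
\]
By symmetry, Cauchy's theorem and the inequality $g(iv)\ge1+\tau v^2$,
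\[
\int_\R|IR|\dd u\ge\Big|\Im\int_0^\infty g(u+i\eta)^2\dd u\Big|=\int_0^\eta g(iv)^2\dd v\ge\eta+\frac{\eta^3}{64}.
\]
Factor $3I^2-R^2=(\sqrt3|I|-|R|)(\sqrt3|I|+|R|)$ and use Cauchy--Schwarz. This shows that $\langle|3I^2-R^2|\rangle^2\le(2Q-1)^2-12\langle|IR|\rangle^2$. As $\langle3I^2-R^2\rangle=Q-2$, we get
\begin{equation}\label{eq:phi}
\phi(\eta)\le\frac12\bigg(Q-2+\sqrt{(2Q-1)^2-\frac{192}{\pi^6}\Big(\eta+\frac{\eta^3}{64}\Big)^2}\,\bigg).
\end{equation}
Substitution in \eqref{eq:phi} and in the definition of $U$ gives the upper bounds below.
\[
\begin{array}{c|ccccccccc}
\eta&0&0.5&1&1.5&2&3&4&5&6\\\hline
\phi\le&0&0.013&0.054&0.135&0.278&0.86&2.09&4.46&9.02\\
U\le&2.834&1.416&0.660&0.301&0.139&0.031&0.0076&0.002&\\
J&0.026&0.056&0.080&0.124&0.296&0.648&1.14&2.19&
\end{array}
\]
Let $\phi_1$ be the piecewise linear interpolant of the row of bounds for $\phi$, with $\phi_1=0$ for $\eta<0$. The last row lists the jumps $J$ of $\phi_1'$. By convexity $\phi\le\phi_1$ on $[0,6]$. Integrating by parts twice and discarding the negative boundary terms at $6$, we find
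\[
\int_0^6\phi U''\le\int_0^6\phi_1U''\le\sum J(\eta)U(\eta)<0.318.
\]
For $\eta\ge6$, \eqref{eq:phi} gives $\phi\le\frac32Q\le\frac34\pi^2e^\eta\eta^{-3}$. Further, $W$ is the Laplace transform of $9\cdot\mathbf 1_{[0,16/3]}*\mathbf 1_{[1,4/3]}$, whose value at $\sigma$ is at most $9\max\{0,\sigma-1\}$. Hence $U''\le W''\le(9e^{-\eta}\eta^{-2})''$, and
\[
\int_6^\infty\phi U''\le\frac{27\pi^2}4\int_6^\infty\big(\eta^{-5}+4\eta^{-6}+6\eta^{-7}\big)\dd\eta<0.022.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:density}}

Take $\delta=10^{-4}$ in Proposition \ref{prop:detector}. That proposition is local, so we first truncate $\psi$. Let $B$ be large, and write $o_B(1)$ for a quantity that tends to zero when $T\to\infty$ and then $B\to\infty$. In the strip $|y|<2B$ put
\[
\psi_B(z):=\max\{0,\psi(z)-B^{-3}\Re(z^2+4B^2)\}.
\]
This function is subharmonic, satisfies $0\le\psi_B\le\psi$, and tends to $\psi$ locally uniformly as $B\to\infty$. By \eqref{eq:psibound} it vanishes when $y\le B+2$ and $|x|\ge e^{\kappa B/2}$. Let $\varrho(y)$ be a translate of a fixed smooth cutoff with values in $[0,1]$, equal to $1$ for $y\le B$ and to $0$ for $y\ge B+1$. Put $\Sigma_B:=\sum_\rho\varrho(y_\rho)\psi_B(z_\rho)$.

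Jutila \cite{Jut} proved that, for each $\delta_1>0$, the number of zeroes with $\beta\ge\sigma\ge\frac12$ and $0<\gamma\le T$ is $\ll_{\delta_1}T^{1-(1-\delta_1)(\sigma-1/2)}\log T$. Thus $O(TLe^{-\pi y})$ zeroes with $0<\gamma\le3T$ have $y_\rho\ge y\ge0$. Zeroes with other ordinates contribute $o(1)$ to $\Sigma$, by \eqref{eq:psibound}. Therefore
\[
\E(\Sigma-\Sigma_B)\ll\frac1{TL}\sum_{0<\gamma\le3T}\int_\R(\psi-\varrho\psi_B)(x+iy_\rho)\dd x+o(1).
\]
The integral is $O(e^{\kappa y_\rho})$, and it tends to zero as $B\to\infty$, uniformly for bounded $y_\rho$. Since $\kappa<\pi$, the right side is $o_B(1)$. By \eqref{eq:CS},
\begin{equation}\label{eq:tail}
\E_*\min\{M,\Sigma-\Sigma_B\}=o_B(1).
\end{equation}

Let $\Omega$ be the rectangle $|x|\le e^{\kappa B/2}$, $B\le y\le B+1$. Let $\mathcal G$ be the set of $t$ for which $|F-1|\le1/2$ throughout $\Omega$. Proposition \ref{prop:detector} and the mean value inequality on unit discs give
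\begin{equation}\label{eq:good}
\E_*(1-\mathbf 1_{\mathcal G})\ll e^{\kappa B/2}W(\kappa(B-1))+o(1)=o_B(1).
\end{equation}
For $t\in\mathcal G$ put $h:=\log|F|-\Re(F-1)$. The Laplacian of $h$ is $2\pi$ times the counting measure of the zeroes of $F$. These include the points $z_\rho$, with multiplicity. Green's formula therefore gives
\begin{equation}\label{eq:green}
2\pi\Sigma_B\le\int\varrho h\dd(\Delta\psi_B)-\iint_\Omega\psi_B\,(2\varrho'\partial_yh+\varrho''h)\dd x\dd y,
\end{equation}
where $\Delta\psi_B$ is a positive measure supported in $y\ge0$. (To justify this, mollify $h$ and use monotone convergence.) On $\Omega$ we have $|h|+|\partial_yh|\ll|F-1|^2+|F'|^2$. So the last term of \eqref{eq:green}, restricted to $\mathcal G$, has weighted mean $\ll e^{\kappa B}W(\kappa(B-1))+o(1)=o_B(1)$.

For the main term, abbreviate $W=W(\kappa y)$ and $U=U(\kappa y)$. Concavity of the logarithm gives $\log|F|^2\le U+|F|^2/(1+W)-1$, which rearranges to
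\[
2h\le U-W+\frac{|F-1-W|^2}{1+W}.
\]
The right side is at least $-W$. By Proposition \ref{prop:detector}, its weighted mean is at most $U+\delta W+o(1)$. Since $W\le16$ we have $W\le6U$. Together with \eqref{eq:good}, this shows that for large $B$
\[
\E_*(h\mathbf 1_{\mathcal G})\le\tfrac12(1+7\delta)U(\kappa y)+o(1),
\]
uniformly on compact subsets of $y\ge0$. Insert this in \eqref{eq:green} and move the Laplacian back. Using $U''\ge0$ and $\psi_B\le\psi$, we get
\begin{align*}
\E_*(\Sigma_B\mathbf 1_{\mathcal G})&\le\frac{1+7\delta}{4\pi}\iint\psi_B\,\frac{\mathrm d^2}{\mathrm dy^2}\big(\varrho(y)U(\kappa y)\big)\dd x\dd y+o_B(1)\\
&\le(1+7\delta)\frac\kappa{4\pi}\int_0^\infty\phi(\eta)U''(\eta)\dd\eta+o_B(1).
\end{align*}
By Lemma \ref{lem:num} the main term is less than $1.0007\cdot\frac3{16}\cdot0.34<0.064$. Finally,
\[
\min\{M,\Sigma\}\le\Sigma_B\mathbf 1_{\mathcal G}+M(1-\mathbf 1_{\mathcal G})+\min\{M,\Sigma-\Sigma_B\},
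\]
and the theorem follows from \eqref{eq:tail} and \eqref{eq:good}. \qed

\end{document}
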